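\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{localtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{define}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathbb M}
\newcommand{\D}{\mathbb D}
\newcommand{\ot}{\otimes}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\Th}{\Theta}
\newcommand{\Vs}{V^\sharp}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\crit}{c_{\mathrm{crit}}}

\title{On semi-infinite duality and freely generated vertex algebras}
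\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper extends semi-infinite duality from Lie algebras to vertex algebras with arbitrary nonlinear operator products, and uses it to decide which of them have a BRST operator.

Let $V$ be a complex vertex superalgebra graded by conformal weight. We call $V$ \emph{freely generated} if there are homogeneous elements $w_1,\dots,w_r$, of parities $p_i$ and weights $\Delta_i\in\frac12\Z$ with $\Delta_i\geq1$, such that the ordered monomials in the $\p^nw_i$ form a basis of $V$ (see [DK1]). The list of pairs $(\Delta_i,p_i)$ is the \emph{type} of $V$. Set
$$\crit=\sum_i(-1)^{p_i}\,2\,(6\Delta_i^2-6\Delta_i+1).$$
Let $\Lambda$ be the ghost system. Its generators $b_i,c^i$ have parity $p_i+1$, weights $\Delta_i,1-\Delta_i$ and ghost numbers $-1,1$, and $[{b_i}_\lambda c^j]=\delta_{ij}$. A \emph{BRST operator} of $V$ is a zero mode $J_{(0)}$ with $J_{(0)}^2=0$, where
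\begin{equation}\label{brst}
J=\sum_ic^iw_i+(\text{terms containing some }\p^nb_j)
\end{equation}
is odd, of weight one and ghost number one. We allow $J$ to be an infinite series in $V\ot\Lambda$. It is automatically finite if $V$ is purely even, and more generally if the weights of the odd generators differ by less than one.

When the operator products of the $w_i$ are linear, their modes span a Lie superalgebra and the theory is classical. The obstruction to a BRST operator is a $2$-cocycle ([F], [FGZ]). The same cocycle pairs the level $k$ of an affine Lie algebra with $-k-2h^\vee$, and the central charge $c$ of the Virasoro algebra with $26-c$. The categories of modules with a Verma flag on the two sides are anti-equivalent ([FF], [A], [S]).

In the nonlinear case BRST operators have been sought one algebra, or one family, at a time. They were found for $W_3$ in [T], for certain quadratic algebras in [SSN], for two copies of $W_3$ in [BLNW], and for $W_4$ and $WB_2$ in [H], [ZC]; see also [IKO]. Existence and uniqueness appear in [ZC] as a working assumption. On the other hand, a computation in [BFGV] shows that the conformal BMS algebra has no BRST operator. One difficulty, pointed out in [BMP], is that there is no triangular decomposition into subalgebras, so the construction of [A] does not apply.

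The strongest earlier result is due to Dhillon [D]. He proved a duality between the derived categories of smooth modules over principal $W$-algebras at dual levels, and so obtained semi-infinite cohomology as a functor. His method uses the presentation of these algebras by Drinfeld--Sokolov reduction. For a general $V$, to our knowledge, there was no candidate for the dual algebra and no criterion for a BRST operator to exist. We prove the following two theorems.

\begin{localtheorem}\label{thm1}
To every freely generated $V$ is attached a freely generated vertex superalgebra $\Vs$ of the same type, with the following properties.
\begin{enumerate}
\item $V^{\sharp\sharp}\cong V$.
\item If $V$ is conformal of central charge $c$, then $\Vs$ is conformal of central charge $\crit-c$.
\item The Zhu algebra of $\Vs$ is opposite to that of $V$. There is an exact anti-equivalence between the categories of graded modules with a finite Verma flag over $V$ and over $\Vs$. It takes the Verma module with finite dimensional top $E$ to the Verma module with top $E^*$.
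\end{enumerate}
\end{localtheorem}

\begin{localtheorem}\label{thm2}
Let $V$ be freely generated.
\begin{enumerate}
\item $V$ has a BRST operator if and only if there is a graded homomorphism $\Vs\to\C$. The operator is then unique up to an inner automorphism.
\item If $V$ is conformal, this happens if and only if $L^\sharp_1\Vs_1=L^\sharp_2\Vs_2=0$, where $L^\sharp$ is the conformal vector of $\Vs$.
\item If $V$ has a conformal vector $L$, $V_1=0$ and $V_2=\C L$, then $V$ has a BRST operator if and only if its central charge is $\crit$.
\end{enumerate}
\end{localtheorem}

Thus fields of weight greater than two impose no conditions of their own. For every freely generated $W$-algebra of type $W(2,\Delta_2,\dots,\Delta_r)$ with all $\Delta_i>2$, the conformal anomaly is the only obstruction. More generally, $\Vs$ classifies the ways of coupling $V$ to a second algebra by a BRST operator (Theorem \ref{represent}). We make no claim about algebras with relations among their generators, nor about the derived categories considered in [D].

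The proofs rest on two ideas. The first comes from M. Zhu [ZM]. The chiral differential operators on a group carry commuting affine actions at dual levels ([AG], [GMS]; see [FS] for the Virasoro algebra). In [ZM] they are turned into a space of matrix coefficients, by means of Voronov's semi-regular module [V] and evaluation at the identity, and information is then carried from one level to the other. We use this picture to \emph{define} the dual level. We embed $V$ in the chiral differential operators on a formal disc and let $\Vs$ be the commutant. A Fock module then serves as the semi-regular module, and evaluation at the origin identifies its top with the dual of the Zhu algebra.

The second idea is a filtration, similar to that of [L], for which all nonlinear terms are of higher order. It reduces every obstruction to a Poincar\'e lemma in the complex of [BKV]. The embedding and its commutant are vertex algebra analogues of the symplectic realizations and dual pairs of [W]. The BRST operator is obtained by conjugating the chiral de Rham differential of [MSV].

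Section 2 contains a lifting theorem for formal vertex algebras. In Section 3 we define $\Vs$ and compute its central charge. In Section 4 we construct the semi-regular module and finish the proof of Theorem \ref{thm1}. Theorem \ref{thm2} is proved in Section 5.

\section{Formal vertex algebras and a lifting theorem}

All spaces are graded by parity, weight and ghost number, and homomorphisms of algebras preserve these gradings. All choices below are homogeneous. We sum over repeated indices, and $\pm$ stands for a sign given by the sign rule.

Let $T$ be a finite dimensional graded space with an even super-skew-symmetric form $(\,,)$, possibly degenerate, which pairs the weights $\Delta$ and $1-\Delta$ and pairs opposite ghost numbers. Let $\F(T)$ be the free field algebra with $[u_\lambda v]=(u,v)$ for $u,v\in T$. As a space it is the polynomial superalgebra in the $\p^nu$. For $n\geq0$, the mode $u_{(-n-1)}$ is multiplication by $\p^nu/n!$, and $u_{(n)}$ is the derivation sending $\p^mv$ to $\delta_{mn}\,n!\,(u,v)$. The kernel of $\p$ is $\C$.

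We give $\p^nu$ the \emph{order} $2n+1$. If $x,y$ have orders $p,q$, then $x_{(n)}y$ has order $p+q-2n-2$.

\begin{define}
A \emph{formal vertex algebra} is a superspace $A$ with a complete separated filtration $A=F^0\supset F^1\supset\cdots$, a vacuum, and products $x_{(n)}y$ such that
\begin{equation}\label{order}
(F^p)_{(n)}F^q\subset F^{p+q-2n-2},
\end{equation}
where $F^p=A$ for $p<0$. We require the vacuum axioms and the Borcherds identity, and that $\gr A=\F(T_A)$ with $T_A=F^1/F^2$ finite dimensional. The gradings are compatible gradings of the quotients $A/F^p$. A homomorphism $B\to A$ preserves the filtrations, and its \emph{linear part} is the induced map $T_B\to T_A$.
\end{define}

The sums in the Borcherds identity converge, because $A_{(n)}A\subset F^{-2n-2}$. The completion $\hat\F(T)$ is an example. Tensor products of formal vertex algebras are always completed.

\begin{lemma}\label{completion}
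If $V$ is freely generated, then $\hat V=\prod_\Delta V_\Delta$ is a formal vertex algebra. The space $T_{\hat V}$ has basis $w_i$ and its form is zero. Conversely, every formal vertex algebra $A$ with $T_A$ of ghost number zero and weights $\geq1$ arises in this way.
\end{lemma}

\begin{proof}
Let $F^p$ be the closed span of the ordered monomials of order $\geq p$, and give the mode $w_{i(n)}$ the order $-2n-1$. The $n$-th mode of a monomial of order $q$ is a sum of products of modes of generators, of total order $q-2n-2$. Now
$$[w_{i(m)},w_{j(n)}]=\sum_{l\geq0}\binom ml(w_{i(l)}w_j)_{(m+n-l)},$$
and $w_{i(0)}w_j$ has positive weight, hence no constant term. So every product on the right has larger order than the left side. The usual straightening procedure, which terminates by induction on the sum of the $\Delta_i$ in a product, now gives \eqref{order} and shows that $\gr\hat V$ is commutative.

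Conversely, the weight spaces of $A$ are finite dimensional. Their direct sum is freely generated by lifts of a basis of $T_A$.
\end{proof}

Let $A$ be a formal vertex algebra, and write $\int y$ for the class of $y$ in $A/\p A$. This quotient is a Lie superalgebra under $[\int x,\int y]=\int x_{(0)}y$, and it acts on $A$ by derivations. Since $\ker\p=\C$ in $\gr A$, we have $\gr(A/\p A)=\gr A/\p\gr A$. Also $\p A\subset F^3$.

The classes of even $\xi\in F^3$ of weight one and ghost number zero form a pronilpotent Lie algebra. Hence the operators $\exp\xi_{(0)}$ form a group $\G(A)$, whose elements we call \emph{inner automorphisms}. It is normal in the group of all automorphisms. An element is fixed by $\exp\xi_{(0)}$ if and only if it is killed by $\xi_{(0)}$.

For $m\geq1$ set $A^{(m)}=\bigoplus_{p\in\Z}F^p/F^{p+m}$. This is an ordinary vertex superalgebra over $\C[\ep]/\ep^m$, where $\ep$ is induced by the inclusions $F^p\subset F^{p-1}$. We have $A^{(m)}/\ep=\gr A$. The ordered monomials in lifts of a basis of $T_A$ form a basis of $A^{(m)}$ over $\C[\ep]/\ep^m$.

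Let $B$ be a second formal vertex algebra, and let $w_i\in F^1B$ lift a basis of $T_B$. A linear map $\iota:T_B\to T_A$, $w_i\mapsto u_i$, is called \emph{regular} if it preserves the forms and there are $v^j\in T_A$ with $(u_i,v^j)=\delta_{ij}$. Then $T_A$ is the direct sum of the span of the $v^j$ and $T'=\iota(T_B)^\perp$.

Introduce variables $\theta^i$ of parity opposite to $w_i$, such that $\theta^iw_i$ has weight one and ghost number zero. Let $\Th$ be the completed free field algebra on the $\theta^i$ with zero form, and $\Th^l$ its part of degree $l$ in the $\p^n\theta^i$. For a $\p$-stable subspace $N$ of $A$ or of $\gr A$, set
$$C^l(N)=(\Th^l\ot N)/\p(\Th^l\ot N).$$
In the case of $\gr A$ we work in one order at a time. For $l\geq1$ the graded $\C[\p]$-module $\gr\Th^l$ is torsion free, hence free. So for $l\geq1$ the functor $C^l$ is exact and commutes with $\gr$. In particular an element of $C^1(N)$ is uniquely of the form $\int\theta^ie_i$.

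\begin{lemma}\label{poincare}
Let $\iota$ be regular and $\delta=(\theta^iu_i)_{(0)}$. The complexes $(\Th^\bullet\ot\gr A,\delta)$ and $(C^\bullet(\gr A),\delta)$ have no cohomology in positive degrees. In degree zero their cohomology is $\F(T')$ and $\F(T')/\p\F(T')$ respectively.
\end{lemma}

\begin{proof}
The operator $\delta$ is the derivation of the polynomial superalgebra that sends $\p^nv^i$ to $\p^n\theta^i$ and kills the other variables. Let $h$ be the derivation that sends $\p^n\theta^i$ to $\p^nv^i$ and kills the other variables. Both commute with $\p$ and preserve the order. The operator $\delta h+h\delta$ counts the factors $\p^nv^i$ and $\p^n\theta^i$.
\end{proof}

\begin{theorem}\label{lifting}
Let $\iota:T_B\to T_A$ be regular.
\begin{enumerate}
\item There is a homomorphism $\phi:B\to A$ with linear part $\iota$.
\item Any two such homomorphisms differ by an element of $\G(A)$.
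\item The commutant $A'$ of $\phi(B)$ is a formal vertex algebra with $T_{A'}=T'$.
\item If $y\in F^pA$ and $y_{(0)}\phi(B)=0$, then $y\in F^pA'+\p A$. Moreover $A'\cap\p A=\p A'$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Y=\int\theta^iw_i\in C^1(B)$, an odd element. The brackets of the generators of $\gr B$ are scalars, so
\begin{equation}\label{YY}
[Y,Y]\in\textstyle\int\Th^2+F^3.
\end{equation}
The elements of $\int\Th^2$ act by zero.

(1) Choose ordered monomials in the $\p^nw_i$, among them the $w_i$, which form a topological $\C[\p]$-basis of $F^1B$. Given lifts $x_i\in F^1A$ of the $u_i$, send each of these monomials to the same monomial in the $x_i$, and send $1$ to $1$. This defines a filtered linear map $\phi:B\to A$ that commutes with $\p$. Set
$$X=\phi Y=\textstyle\int\theta^ix_i,\qquad R=[X,X]-\phi[Y,Y]\in C^2(A).$$
Since $\iota$ preserves the forms, $R\in F^3$. Suppose that $R\in F^{m+2}$ with $m\geq1$.

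We claim that $\phi$ induces a homomorphism $B^{(m)}\to A^{(m)}$. We have
$$R=\sum_{n\geq0}\pm\frac1{n!}\int(\p^n\theta^i)\,\theta^j\ot\rho_{ijn},\qquad \rho_{ijn}=x_{i(n)}x_j-\phi(w_{i(n)}w_j).$$
As $\phi$ commutes with $\p$, the $\rho_{ijn}$ satisfy the skew-symmetry relation of a $\lambda$-bracket. Hence the variational derivative of $R$ in $\theta^j$ is $2\sum\pm\frac1{n!}\p^n\theta^i\ot\rho_{ijn}$, and so $\rho_{ijn}\in F^{m-2n}$. This says that $x_{i(n)}x_j=\phi(w_{i(n)}w_j)$ in $A^{(m)}$ for $n\geq0$.

Let $\Gamma$ be the $\C[\ep]$-subalgebra of $B^{(m)}\times A^{(m)}$ generated by the pairs $(w_i,x_i)$. It contains the graph of $\phi$. The nonnegative products of its generators lie on this graph, so they are scalars modulo $\ep\Gamma$. Thus $\Gamma/\ep\Gamma$ is spanned by ordered monomials, and by Nakayama's lemma so is $\Gamma$. The first components of these monomials form a basis of $B^{(m)}$. Therefore $\Gamma$ equals the graph of $\phi$, which proves the claim.

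By the claim and \eqref{YY},
$$[X,\phi[Y,Y]]\equiv\phi[Y,[Y,Y]]=0\pmod{F^{m+3}}.$$
Since also $[X,[X,X]]=0$, the class of $R$ in order $m+2$ is $\delta$-closed. By Lemma \ref{poincare} it is the class of $-2[X,\int\theta^ie_i]$ for some $e_i\in F^{m+1}A$. Replace $x_i$ by $x_i+e_i$. Modulo $F^{m+3}$ this adds $2[X,\int\theta^ie_i]$ to $[X,X]$, and by \eqref{YY} it does not change $\phi[Y,Y]$. So the new $R$ lies in $F^{m+3}$. In the limit $R=0$, and by the claim $\phi$ is a homomorphism.

(2) Let $\phi,\phi'$ be homomorphisms with $e_i=\phi'(w_i)-\phi(w_i)\in F^{m+1}$, $m\geq1$. They agree on $B^{(m)}$, so \eqref{YY} gives
$$[\phi'Y,\phi'Y]-[\phi Y,\phi Y]=(\phi'-\phi)[Y,Y]\in F^{m+3}.$$
Hence the class of $\int\theta^ie_i$ in order $m+2$ is $\delta$-closed. It is therefore the class of $[\phi Y,\int\xi]$ for some $\xi\in F^{m+2}A$. Then $\exp(\xi_{(0)})\phi'(w_i)\equiv\phi(w_i)$ modulo $F^{m+2}$. The product of these successive corrections converges in $\G(A)$.

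(3) Clearly $\gr A'\subset\F(T')$. Let $y\in F^pA$ lift an element of $\F(T')$ of order $p$, and let $X=\phi Y$. The element
$$Xy=\sum_{n\geq0}\frac1{n!}\,\p^n\theta^i\ot\phi(w_i)_{(n)}y$$
lies in $F^q$ for some $q>p$, and it vanishes if and only if $y\in A'$. In $A^{(q-p)}$ the class of $y$ commutes with the $\phi(w_i)$, hence with the image of $B^{(q-p)}$. By \eqref{YY} it follows that $2X(Xy)=(\phi[Y,Y])y\in F^{q+1}$. So the class of $Xy$ in order $q$ is $\delta$-closed, and Lemma \ref{poincare} gives $z\in F^qA$ with $X(y-z)\in F^{q+1}$. In the limit we get an element of $A'$ with the same leading term as $y$.

(4) The class $\bar y$ of $y$ in order $p$ satisfies $\delta\int\bar y=0$. By Lemma \ref{poincare} and (3), $y\in F^pA'+\p F^{p-2}A+F^{p+1}A$. The last component again satisfies the hypothesis, so we may iterate.

Finally, let $\p y\in A'$ and $x\in\phi(B)$. Then $nx_{(n-1)}y=-\p(x_{(n)}y)$ for all $n\geq1$. Hence $x_{(n-1)}y\in\bigcap_l\p^lA=0$, and $y\in A'$.
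\end{proof}

\section{Realization of $V$ inside a $\beta\gamma$-system}

Fix a freely generated $V$. Let $D$ be the completed free field algebra on $\beta_i,\gamma^i$, of parity $p_i$ and weights $\Delta_i,1-\Delta_i$, with $(\beta_i,\gamma^j)=\delta_{ij}$ and $(\beta_i,\beta_j)=(\gamma^i,\gamma^j)=0$.

The map $w_i\mapsto\beta_i$ is regular. By Theorem \ref{lifting} it lifts to a homomorphism $\hat V\to D$, unique up to $\G(D)$. This homomorphism is injective on $\gr\hat V$, and we regard $\hat V$ as a subalgebra of $D$.

\begin{define}
The \emph{semi-infinite dual} $\Vs$ of $V$ is the direct sum of the weight spaces of the commutant of $\hat V$ in $D$.
\end{define}

\begin{prop}\label{dual}
$\Vs$ is freely generated by elements $w_i^\sharp\in-\beta_i+F^2D$ of weights $\Delta_i$. Its commutant in $D$ is $\hat V$, and $V^{\sharp\sharp}\cong V$.
\end{prop}

\begin{proof}
The span of the $\beta_i$ is its own orthogonal complement. So the first statement follows from Theorem \ref{lifting} (3) and Lemma \ref{completion}. For the same reason the commutant of $\Vs$ has the same associated graded as its subalgebra $\hat V$, hence equals $\hat V$. After the automorphism $\beta\mapsto-\beta$, $\gamma\mapsto-\gamma$ of $D$, the inclusion of $\Vs$ is an embedding of the kind that defines $V^{\sharp\sharp}$.
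\end{proof}

By a conformal vector we mean a Virasoro element $L$ such that $L_{(0)}=\p$ and $L_{(1)}$ is the weight operator. The algebra $D$ has the standard quadratic conformal vector $\omega_D$, of central charge $\crit$.

\begin{prop}\label{charge}
If $V$ has a conformal vector $L$ of central charge $c$, then $\Vs$ has a conformal vector $L^\sharp$ of central charge $\crit-c$.
\end{prop}

\begin{proof}
Let $y=\omega_D-L$. Both $y_{(0)}$ and $y_{(1)}$ kill $V$. By Theorem \ref{lifting} (4), $y\in\Vs+\p z'$ for some $z'$ of weight one. On $V$ we have $z'_{(0)}=-y_{(1)}=0$, so in turn $z'\in\Vs+\p z$ with $z$ of weight zero. Hence there is $L^\sharp\in\Vs_2$ with
$$\omega:=L+L^\sharp=\omega_D-\p^2z.$$
The modes $(\p^2z)_{(0)}$ and $(\p^2z)_{(1)}$ vanish. So $\omega_{(0)}=\p$ and $\omega_{(1)}$ is the weight operator, and the same holds for $L^\sharp$ acting on $\Vs$. For weight reasons $L^\sharp_{(3)}L^\sharp$ is a scalar $c^\sharp/2$ and the higher products vanish. Skew-symmetry then gives $L^\sharp_{(2)}L^\sharp=0$. Thus $L^\sharp$ is a conformal vector, and
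$$\frac{c+c^\sharp}2=\omega_{(3)}\omega=\frac{\crit}2-\omega_{D(3)}\p^2z-6z_{(1)}\omega.$$
Modulo $\p D$ we have $\omega_{D(3)}\p^2z\equiv6\,\omega_{D(1)}z=0$ and $z_{(1)}\omega\equiv\omega_{(1)}z=0$. Since $\p D$ contains no nonzero scalar, $c+c^\sharp=\crit$.
\end{proof}

This proves parts (1) and (2) of Theorem \ref{thm1}.

\begin{remark}
It follows that the central charges of the freely generated conformal algebras of a given type form a set stable under $c\mapsto\crit-c$. This is a restriction even for algebras that exist only at isolated central charges. For comparison, the lists in [B] contain the irrational values $134\pm60\sqrt5$ for type $W(2,5)$ and $350\pm252\sqrt2$ for type $W(2,8)$. For these types $\crit$ is $268$ and $700$.
\end{remark}

\section{The semi-regular module $S$ and duality of categories}

For $y$ of weight $\Delta$ write $y_n=y_{(n+\Delta-1)}$. Modules in this section are $\frac12\Z$-graded and bounded below, and $y_n$ lowers the degree by $n$. For a $V$-module $N$, let $\Sing_VN$ be the space of vectors killed by all $y_n$ with $y\in V$ and $n>0$.

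We recall some standard facts (see [ZY], [DK2]). The Zhu algebra $\A$ of $V$ acts on $\Sing_VN$ by zero modes. It is spanned by the ordered monomials in the $w_{i,0}$ with $\Delta_i\in\Z$. The Verma module $\M(E)$ of an $\A$-module $E$ has degree zero part $E$ and satisfies
$$\Hom_V(\M(E),N)=\Hom_\A(E,\Sing_VN).$$
It is spanned by the ordered monomials in the $w_{i,n}$, $n<0$, applied to $E$.

Let $\mathcal M(V)$ be the category of modules with a finite filtration whose factors are degree shifts of Verma modules $\M(E)$ with $\dim E<\infty$. We write $\A^\sharp$ and $\M^\sharp$ for the objects attached to $\Vs$.

Give $\beta_i$ the \emph{charge} $\Delta_i$, $\gamma^i$ the charge $-\Delta_i$, and $\p$ the charge zero. A monomial of weight $\Delta$ has charge $\Delta-m$, where $m$ is the number of factors $\gamma$ plus the number of derivatives. There are finitely many monomials with given $\Delta$ and $m$. So an element of $D$ of weight $\Delta$ is a series of terms whose charges are at most $\Delta$ and tend to $-\infty$.

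The part of $w_i\in D$ of charge $\Delta_i$ is $\beta_i$ plus a polynomial in the $\beta_j$ of smaller weight. After triangular changes of the generators of $V$ and $\Vs$, we may assume in this section that
\begin{equation}\label{leading}
w_i=\beta_i+(\text{lower charge}),\qquad w_i^\sharp=-\beta_i+(\text{lower charge}).
\end{equation}

Consider the Fock module of the uncompleted $\beta\gamma$-system generated by a vector of degree and charge zero that is killed by the $\beta_{i,n}$ with $n\geq0$ and the $\gamma^i_n$ with $n>0$. In each degree its charges are bounded above, with finite dimensional components. Completing in each degree, we get the \emph{semi-regular module}
$$S=\C[\beta_{i,-n},\gamma^i_{-n}]_{n>0}\ot S_0,\qquad S_0=\C[[\gamma^i_0:\Delta_i\in\Z]].$$
For $n\geq0$ the mode $\beta_{i,n}$ is the partial derivative in $\gamma^i_{-n}$.

The modes of homogeneous elements of $D$ act on each $S_d$ by convergent series. The Borcherds identity holds by continuity. Indeed, on $S_d$ its only unbounded sum involves the products $x_{(n)}y$ with $n\to\infty$, and their charges are bounded by their weights, which tend to $-\infty$. In particular $S$ is a $V\ot\Vs$-module.

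Let $\ev:S_0\to\C$ be evaluation at the origin.

\begin{lemma}\label{top}
The map $S_0\to\A^*$, $s\mapsto(a\mapsto\ev(as))$, is bijective, and the same holds for $\A^\sharp$. There is an anti-isomorphism of superalgebras $\sigma:\A^\sharp\to\A$ with $\ev\circ a=\ev\circ\sigma(a)$. For a finite dimensional $\A$-module $E$, composition with $\ev$ is an isomorphism of $\A^\sharp$-modules $\Hom_\A(E,S_0)\cong E^*$.
\end{lemma}

\begin{proof}
Let $a$ be an ordered monomial in the $w_{i,0}$, and let $e$ be the sum of the $\Delta_i$ occurring in it. By \eqref{leading}, $\ev\circ a$ vanishes in charges below $-e$. In charge $-e$ it is the corresponding partial derivative at the origin. So these functionals form a basis of the continuous dual of $S_0$. As the monomials span $\A$, the map $a\mapsto\ev\circ a$ identifies $\A$ with this continuous dual. The same argument applies to $\A^\sharp$.

This proves the first statement and defines the bijection $\sigma$. It reverses products because the two actions commute. The last statement is Frobenius reciprocity for the coinduced module $\A^*$; the inverse map sends a functional on $E$ to its matrix coefficients.
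\end{proof}

\begin{lemma}\label{sing}
$\Sing_VS=\bigoplus_uuS_0$, where $u$ runs over the ordered monomials in the $w^\sharp_{i,n}$ with $n<0$. Each $u$ is injective on $S_0$.
\end{lemma}

\begin{proof}
Each $uS_0$ lies in $\Sing_VS$, because $\Vs$ commutes with $V$. By \eqref{leading}, the leading part of $u$ is, up to sign, multiplication by the corresponding monomial in the $\beta_{i,n}$. This gives injectivity and shows that the sum is direct.

The component of highest charge of a homogeneous singular vector is killed by the $\beta_{i,n}$ with $n>0$. So it involves no $\gamma^i_{-n}$ with $n>0$, and it is the leading term of an element of $\bigoplus uS_0$. Subtract this element and repeat. The process converges, since only finitely many $u$ have a given degree.
\end{proof}

\begin{lemma}\label{ext}
Let $\dim E<\infty$. Every exact sequence of graded $V$-modules $0\to S\to N\to\M(E)\to0$ splits, for any degree shift of $\M(E)$.
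\end{lemma}

\begin{proof}
Choose a homogeneous linear lift $x:E\to N$. Let $u$ be a product of modes $w_{i,n}$ whose indices $n$ have nonnegative sum. Then $uE\subset E$, so we have a map $y(u)=ux-xu:E\to S$. Put $y_{i,n}=y(w_{i,n})$ for $n\geq0$. For degree reasons only finitely many $y_{i,n}$ are nonzero. Choose $\kappa$ such that the image of each $y_{i,n}$ has charge at most $\kappa+\Delta_i$.

If the $\Delta_i$ occurring in $u$ have sum at most $e$, then $y(u)$ has charge at most $\kappa+e$. To see this, straighten $u$ so that the indices increase from left to right. If $u=u'w_{i,n}$ with $n>0$, then $y(u)=u'y_{i,n}$. Otherwise all indices are zero, and we use induction and $y(w_{i,0}u')=w_{i,0}y(u')+y_{i,0}u'$.

The commutator $[w_{i,n},w_{j,m}]$ is a sum of products with $e\leq\Delta_i+\Delta_j-1$. For $n,m\geq0$ we have $y(w_{i,n}w_{j,m})=w_{i,n}y_{j,m}+y_{i,n}w_{j,m}$. Let $\bar y_{i,n}$ be the component of $y_{i,n}$ of charge $\kappa+\Delta_i$. Taking components of charge $\kappa+\Delta_i+\Delta_j$, we find
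$$\beta_{i,n}\bar y_{j,m}=(-1)^{p_ip_j}\beta_{j,m}\bar y_{i,n}.$$
By the polynomial Poincar\'e lemma, $\bar y_{i,n}=\beta_{i,n}z$ for some $z:E\to S$ of charge $\kappa$. Replacing $x$ by $x-z$ lowers $\kappa$ by at least $\frac12$. In the limit all $y_{i,n}$ vanish. Then $x$ is an $\A$-map $E\to\Sing_VN$, and it extends to a splitting.
\end{proof}

\begin{theorem}\label{duality}
The functors $\D=\Hom_V(-,S)$ and $\D^\sharp=\Hom_{\Vs}(-,S)$ are mutually inverse exact anti-equivalences between $\mathcal M(V)$ and $\mathcal M(\Vs)$. Moreover $\D\,\M(E)\cong\M^\sharp(E^*)$.
\end{theorem}

Here $\Hom$ includes maps of all degrees and parities, and is graded by them.

\begin{proof}
By Lemmas \ref{sing} and \ref{top},
$$\D\,\M(E)=\Hom_\A(E,\Sing_VS)=\bigoplus_uu\Hom_\A(E,S_0)=\bigoplus_uuE^*.$$
So the natural map $\M^\sharp(E^*)\to\D\,\M(E)$ takes a spanning set to a basis, and is an isomorphism. By Lemma \ref{ext} and induction on the length of a flag, $\D$ preserves short exact sequences in $\mathcal M(V)$. It therefore takes values in $\mathcal M(\Vs)$. The same statements hold for $\D^\sharp$, by symmetry.

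The evaluation map $\M(E)\to\D^\sharp\D\,\M(E)=\M(E^{**})$ restricts to the canonical map $E\to E^{**}$, so it is an isomorphism. By the five lemma, evaluation is an isomorphism on all of $\mathcal M(V)$, and likewise on $\mathcal M(\Vs)$.
\end{proof}

Together with Lemma \ref{top}, this completes the proof of Theorem \ref{thm1}.

\section{BRST operators of the vertex algebra $V$}

Let $M$ be a second freely generated vertex superalgebra, of any type; $M=\C$ is allowed. We identify $T_{\hat M}$ with the span of its generators. Set $P=\hat V\ot\hat M\ot\hat\Lambda$.

\begin{define}
A \emph{BRST charge} for $(V,M)$ is a class $Q=\int J\in P/\p P$ with $[Q,Q]=0$, where $J$ is odd, of weight one and ghost number one, and
$$J\equiv c^i(w_i+\mu_i)\pmod{F^3}$$
for some $\mu_i\in T_{\hat M}$. Two charges are \emph{equivalent} if they differ by an element of $\G(P)$.
\end{define}

\begin{lemma}\label{compare}
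\begin{enumerate}
\item $[Q,Q]=0$ if and only if $J_{(0)}^2=0$.
\item If the weights of the odd $w_i$ differ by less than one, then $J$ is a finite sum.
\item Let $M=\C$. Every BRST operator comes from a BRST charge, and every BRST charge is equivalent to one with a current of the form \eqref{brst}.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $2J_{(0)}^2=(J_{(0)}J)_{(0)}$. If this vanishes, Theorem \ref{lifting} (4) for $\hat\Lambda\subset P$ gives $J_{(0)}J\in\hat V\ot\hat M+\p P$. As its ghost number is two, $J_{(0)}J\in\p P$. The converse is clear.

(2) Choose a real $\nu$ with $\Delta_i-1<\nu<\Delta_i$ for all odd $w_i$, and add $\nu$ times the ghost number to the weight. Every even variable now has positive weight, and only finitely many variables have weight below a given bound. So there are finitely many monomials of given weight and ghost number.

(3) A monomial of ghost number one containing some $\p^nb_j$ has at least three factors, so it lies in $F^3$. This proves the first statement.

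Conversely, modulo $\p P$ and such monomials, the current of a charge is $c^i(w_i+y_i)$ with $y_i\in F^p\hat V$ and $p\geq2$. Write the class of $y_i$ in order $p$ as $\sum y_{ijn}\p^nw_j$. On $\gr P$ the charge acts as the derivation $b_j\mapsto\pm w_j$. Hence a lift $\xi\in F^{p+1}$ of $\sum\pm c^iy_{ijn}\p^nb_j$, with suitable signs, satisfies $[\int\xi,Q]\equiv-\int c^iy_i$ modulo $F^{p+2}$. Applying $\exp\xi_{(0)}$ replaces $p$ by $p+1$, and we pass to the limit.
\end{proof}

Set $A=\hat M\ot D\ot\hat\Lambda$, and let $t:\hat V^\sharp\to A$ be the inclusion. By Theorem \ref{lifting} (3), the commutant of $\Vs$ in $A$ is $P$. By Theorem \ref{lifting} (4), $P/\p P$ is a Lie subalgebra of $A/\p A$.

Let $Q_0=\int c^i\beta_i$, and let $d$ be its action on $A$. This is the chiral de Rham differential of $D\ot\hat\Lambda$, that is, the derivation with $d\gamma^i=c^i$ and $db_i=\pm\beta_i$. The derivation in the opposite direction is a homotopy that commutes with $\p$ and preserves the order, as in Lemma \ref{poincare}. Hence
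\begin{equation}\label{derham}
\ker d=\hat M\oplus dA,\qquad\gr(dA)=d(\gr A).
\end{equation}
For the same reason, the cohomology of $d$ on $\gr A$, on $A/\p A$ and on $\gr A/\p\gr A$ comes from the factor $\hat M$. In particular it lies in ghost number zero.

\begin{lemma}\label{dglift}
Let $f:\Vs\to M$ be a homomorphism with linear part $w_i^\sharp\mapsto\mu_i$. There is a homomorphism $\phi:\hat V^\sharp\to A$ with linear part $w_i^\sharp\mapsto\mu_i-\beta_i$ such that $\phi-f$ takes values in $dA$. Any two such homomorphisms differ by an element of $\G(A)$ that fixes $Q_0$.
\end{lemma}

\begin{proof}
The linear part is regular. The $\mu_i$ are central in $\gr A$, so $\delta=-(\theta^i\beta_i)_{(0)}$, which anticommutes with $d$. Let $K^g$ be the part of $d(\gr A)$ of ghost number $g$. We claim that
\begin{equation}\label{vanish}
H^l(C^\bullet(K^g),\delta)=0\qquad(l\geq1,\ g\leq0).
\end{equation}
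Fix the order. Then $C^l$ vanishes for large $l$, so we may use descending induction on $l$. For $g\leq0$ the sequence
$$0\to K^{g-1}\to(\gr A)^{g-1}\xrightarrow{\,d\,}K^g\to0$$
is exact. Write a cocycle $x\in C^l(K^g)$ as $dy$. Then $\delta y$ is a cocycle in $C^{l+1}(K^{g-1})$, so by induction $\delta y=\delta y'$ with $y'\in C^l(K^{g-1})$. By Lemma \ref{poincare}, $y-y'=\delta z$ for some $z$. Thus $x=-\delta(dz)$, which proves \eqref{vanish}.

Now repeat the proof of Theorem \ref{lifting} (1), starting from $x_i=f(w_i^\sharp)-\beta_i$. The space $dA$ is a closed ideal in $\ker d$, and $f$ is a homomorphism. So as long as $x_i\in f(w_i^\sharp)+dA$, the map $\phi-f$ takes values in $dA$ and $R\in C^2(dA)$. By \eqref{derham} and \eqref{vanish} with $l=2$, the corrections $e_i$ can be taken in $dA$. This proves existence.

In the proof of Theorem \ref{lifting} (2) the differences $e_i$ now lie in $dA$. By \eqref{vanish} with $l=1$ we can take $\xi\in dA$. Then $\exp\xi_{(0)}$ fixes $Q_0$ and acts trivially on $\ker d/dA$, so the induction continues.
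\end{proof}

\begin{theorem}\label{represent}
Equivalence classes of BRST charges for $(V,M)$ are in bijection with homomorphisms $\Vs\to M$. A charge with leading term $c^i(w_i+\mu_i)$ corresponds to a homomorphism with linear part $w_i^\sharp\mapsto\mu_i$.
\end{theorem}

\begin{proof}
The derivation $-(\gamma^i\mu_i)_{(0)}$ preserves the filtration of $A$. On $\gr A$ it sends $\beta_i$ to $\mu_i$ and kills the other generators, so it is nilpotent on each $A/F^p$. Its exponential $\tau$ is an automorphism of $A$ with linear part $\beta_i\mapsto\beta_i+\mu_i$.

\emph{The map.} Let $Q$ be a charge. We first find $\psi\in\G(A)\tau$ with $\psi Q_0=Q$. We have $\tau^{-1}Q=Q_0+q$ with $q\in F^p$, $p\geq3$. Since $[Q,Q]=0$, the class of $q$ in order $p$ is $d$-closed. Its ghost number is one, so it is the class of $d\int\xi$ for some $\xi\in F^p$. Then $\exp(\xi_{(0)})(Q_0+q)\in Q_0+F^{p+1}$, and iteration gives $\psi$.

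As $Q$ kills $\Vs$, the homomorphism $\phi=\psi^{-1}t$ takes values in $\ker d$. Its linear part is $w_i^\sharp\mapsto\mu_i-\beta_i$. Composing it with $\ker d\to\ker d/dA=\hat M$ gives a homomorphism $f_Q:\Vs\to M$ with linear part $w_i^\sharp\mapsto\mu_i$.

Another choice of $\psi$ has the form $\psi\exp\xi_{(0)}$ with $\xi\in F^3$ and $d\int\xi=0$. The space $F^3\hat M$ has no vectors of weight one, so $\xi\in dA+\p A$. Hence $\exp\xi_{(0)}$ acts trivially on $\ker d/dA$, and $f_Q$ does not depend on $\psi$. Elements of $\G(P)$ extend to elements of $\G(A)$ that fix $\Vs$ pointwise. So $f_Q$ depends only on the equivalence class of $Q$.

\emph{Surjectivity.} Given $f$, take $\phi$ as in Lemma \ref{dglift}. The homomorphisms $\tau\phi$ and $t$ have the same regular linear part. By Theorem \ref{lifting} (2), $\psi\phi=t$ for some $\psi\in\G(A)\tau$. Put $Q=\psi Q_0$. Then $[Q,Q]=0$, and $Q$ has leading term $c^i(\beta_i+\mu_i)$. Since $d\phi=0$, the class $Q$ kills $\Vs$, so $Q\in P/\p P$ by Theorem \ref{lifting} (4). Thus $Q$ is a charge, and $f_Q=f$.

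\emph{Injectivity.} Suppose $f_Q=f_{Q'}$. Then $Q$ and $Q'$ have the same $\mu_i$. Choose $\psi,\phi$ for $Q$ and $\psi',\phi'$ for $Q'$ as above. By Lemma \ref{dglift}, $\phi'=\eta\phi$ for some $\eta\in\G(A)$ fixing $Q_0$. The automorphism $\psi'\eta\psi^{-1}$ lies in $\G(A)$, takes $Q$ to $Q'$, and fixes $\Vs$ pointwise. Write it as $\exp\xi_{(0)}$. Then $\xi_{(0)}\Vs=0$, and by Theorem \ref{lifting} (4) we may take $\xi\in F^3P$. So $Q$ and $Q'$ are equivalent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
There is at most one graded homomorphism $\Vs\to\C$. So (1) follows from Theorem \ref{represent} with $M=\C$ and Lemma \ref{compare}.

Such a homomorphism exists if and only if $\Vs_{>0}$ is an ideal. This clearly implies $L_1^\sharp\Vs_1=L_2^\sharp\Vs_2=0$. Conversely, assume these equalities, and let $I$ be the ideal generated by $L^\sharp$. It contains $L_0^\sharp\Vs=\Vs_{>0}$. It is spanned by the elements $y_{(n)}L^\sharp$, so by skew-symmetry $I\subset\sum_nL_n^\sharp\Vs$. The operators $L_1^\sharp$ and $L_2^\sharp$ generate all $L_n^\sharp$ with $n>0$. Hence the weight zero part of $I$ lies in $L_1^\sharp\Vs_1+L_2^\sharp\Vs_2=0$. Thus $I=\Vs_{>0}$, which proves (2).

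In the situation of (3) we have $\Vs_1=0$ and $\Vs_2=\C L^\sharp$, because $\Vs$ has the same type as $V$. By Proposition \ref{charge}, $L_2^\sharp L^\sharp=(\crit-c)/2$. So (3) follows from (2).
\end{proof}

\begin{remark}
By Theorem \ref{represent}, a charge for which the $\mu_i$ form a basis of $T_{\hat M}$ exists if and only if $M\cong\Vs$. So a known BRST complex identifies the dual. The complexes of [F] and [FGZ] show that $\sharp$ acts on universal affine vertex algebras by $k\mapsto-k-2h^\vee$, and on universal Virasoro vertex algebras by $c\mapsto26-c$. The complex of [BLNW] shows that it acts on $W_3$ by $c\mapsto100-c$, for generic $c$.
\end{remark}

\end{document}
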